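# Finite-time blowup of the three-dimensional micropolar equations with smooth forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been an open problem whether smooth solutions of the classical three-dimensional (3D) incompressible micropolar equations can become singular. This paper settles the problem in the presence of smooth external forcing. For all positive values of the four viscosities, we construct a smooth compactly supported force and torque under which a fluid initially at rest develops unbounded velocity and unbounded microrotation in finite time. The proof builds on the strategy of the recent forced Navier–Stokes blowup. The main new point is that the term $\nabla\nabla\cdot w$ allows oscillations to transport momentum and microrotation independently.

## 1. Introduction

Eringen [5] introduced micropolar fluids to describe suspensions whose particles can spin independently of the surrounding flow. Their velocity $u$, microrotation $w$ and pressure $p$ satisfy

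$$
\begin{cases}
\partial_tu+u\cdot\nabla u-(\nu+\kappa)\Delta u+\nabla p=2\kappa\nabla\times w+f_1,\\
\partial_tw+u\cdot\nabla w+4\kappa w-\gamma\Delta w-\mu\nabla\nabla\cdot w=2\kappa\nabla\times u+f_2,\\
\nabla\cdot u=0,\qquad x\in\mathbb R^3 .
\end{cases}\tag{1.1}
$$

Here $\nu,\kappa,\gamma,\mu>0$ are the viscosities, $f_1$ is a body force and $f_2$ is a body torque.

System (1.1) has global weak solutions, local strong solutions and global small solutions [1, 8, 14]. In two dimensions it is globally regular, even with partial dissipation [3, 4]. In three dimensions, Wang, Wu and Ye [17] proved global regularity after replacing the two Laplacians by $(-\Delta)^\alpha$ and $(-\Delta)^\beta$, where $\alpha\ge\frac54$ and $\alpha+\beta\ge\frac74$. Their motivation was the singularity problem for the classical system, which is still listed as open in [6].

For the Navier–Stokes equations the situation changed recently. Córdoba, Martínez-Zoroa and Zheng [2] obtained forced blowup with weak fractional dissipation. OpenAI [15] then constructed blowup for the classical equations with a smooth force. Lei and Ren explained that construction [10], simplified it [11] and made the force Gevrey [12]. As reported in [11, 12], Alpöge and Buckmaster have announced an unforced Navier–Stokes singularity.

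These results do not directly give a singularity of (1.1) with smooth forcing. Taking $w=0$ requires the unbounded torque $-2\kappa\nabla\times u$. Solving for $w$ instead feeds $2\kappa\nabla\times w$ back into a strongly unstable flow. We therefore construct the two fields together.

**Theorem 1.1.** *Let $\nu,\kappa,\gamma,\mu>0$ and $T_*>0$, and let $\mathcal B$ be an open ball centered at the origin. There exist $h\in(0,\frac1{10}]$, fields $f_1,f_2\in C_c^\infty(\mathcal B\times(0,\infty))$ and a solution of (1.1) with zero initial data that has the following properties. It is supported in $\mathcal B$, it is smooth on $(\mathbb R^3\times[0,T_*])\setminus\{(0,T_*)\}$, and*

$$
(u,w)\in L^\infty(0,T_*;L^2)\cap L^2(0,T_*;H^1).
$$

*As $t\uparrow T_*$,*

$$
\|u(t)\|_{L^\infty}\approx (T_*-t)^{-\frac12-h},\qquad \|w(t)\|_{L^\infty}\approx (T_*-t)^{-h}.
$$

*In particular, with these data (1.1) has no solution in $L^\infty(0,T_*;H^s)$ for $s>\frac52$.*

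Here $A\approx B$ means that $A/B$ lies between two positive constants.

**Remark 1.1.** No relation among the viscosities is needed. Since the solution has compact support, the theorem also holds on the torus and in any domain with no-slip conditions. We make no claim about the unforced problem or about $\mu=0$.

We now describe the proof. Its general scheme comes from [15]. A slender self-similar vortex solves the equations in an analytic core. Outside the core it needs additional radial fluxes, which are supplied by short pulses. The pulses grow from negligible seeds by centrifugal instability [7, 13] and are then damped by viscosity. We also take from [15] the similarity variables, the cone condition for the momentum flux and its relaxation, the flat exit from the core, the matching of moments, and the cycle of wave and mean corrections with an auxiliary periodic variable. The balance of axial and angular energy in the far field appears in [11], and pulses of polynomial duration appear in [12]. We use no theorem from these papers.

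The new difficulty is the axial microrotation. It solves an advection–diffusion equation at leading order, and the pulses mix it. When $\mu=0$, the flux of microrotation carried by our pulses is determined by their momentum flux, so errors in this equation cannot be corrected. We show that for $\mu>0$ three pulse directions give three independent fluxes.

The attainable fluxes form a restricted cone, so a new profile is required. Its microrotation must decrease radially outside the core, with a two-sided constraint on the gradient. We let the pulses act at all radii outside the core, which removes the need for an exact exterior solution. A localized spin-down of the core handles arbitrary ratios $\gamma/(\nu+\kappa)$.

Section 2 defines admissible profiles and states their existence as Theorem 2.3. Section 3 proves Theorem 2.3, and Section 4 proves Theorem 1.1. Appendix A contains three auxiliary lemmas.

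## 2. Admissible profiles

From now on we write $\nu$ for $\nu+\kappa$ and place the singular time at $t=0$. We use cylindrical coordinates and set $y=r^2/2$. Let $0\le h\le\frac1{10}$. Homogeneity on $\mathcal D=\{y\ge0,\ t\le0\}\setminus\{0\}$ refers to the weights $1,\frac12-h,1$ for $y,z,t$. Define

$$
q-z^2q^{2h}=-t,\qquad \eta=zq^{h-1/2}\in[-1,1],\qquad X=y/q\in[0,\infty].
$$

A *profile* consists of functions

$$
\Omega=q^{-1-h}\Omega(X,\eta)>0,\qquad W=q^{-\frac12-h}W(X,\eta),\qquad \Theta=q^{-h}\Big(\frac ch+\vartheta(X,\eta)\Big),
$$

and a pressure of degree $-1-2h$ with $p_y=\Omega^2$. For $h=0$ we take $\Theta=-c\log q+\vartheta$. Estimates for profiles are stated at $q=1$. Put

$$
\Gamma=2y\Omega,\qquad \psi=\int_0^yW\,dy,\qquad V=-\psi_z,\qquad D=\partial_t+V\partial_y+W\partial_z .
$$

The profile represents $u=\frac Vre_r+r\Omega e_\theta+We_z$ and $w=\Theta e_z$. With $L=1-2h\eta^2$ and $\overline W=\psi/y$, the chain rule gives

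$$
\begin{gathered}
D(q^{-a}f)=q^{-a-1}(a\,\mathcal Uf+\mathcal VXf_X+\mathcal Hf_\eta),\qquad L\mathcal U=1-2\eta W,\\
L\mathcal V=1-(1-2h)\eta\overline W-(1-\eta^2)\overline W_\eta,\qquad L\mathcal H=(\tfrac12-h)\eta+(1-\eta^2)W .
\end{gathered}\tag{2.1}
$$

The radial fluxes required by the profile are

$$
r^2P_1=-\int_0^yD\Gamma,\qquad rP_2=-\int_0^y(DW+p_z),\qquad rP_3=F:=2\kappa\Gamma-\int_0^yD\Theta .
$$

In terms of the moments

$$
(m_1,\dots,m_6)=\int_0^y(\Gamma,\ W,\ \Theta,\ \Gamma W,\ \Theta W,\ W^2-y\Omega^2)\,dy,
$$

they are

$$
\begin{gathered}
r^2P_1=-\partial_tm_1-\partial_zm_4-V\Gamma,\qquad rP_2=-\partial_tm_2-\partial_z(m_6+yp)-VW,\\
F=2\kappa\Gamma-\partial_tm_3-\partial_zm_5-V\Theta .
\end{gathered}\tag{2.2}
$$

Set

$$
g=(g_1,g_2)=-(r\Omega_r,W_r),\qquad g_3=-\Theta_r,\qquad T=P-\varepsilon(\nu g_1,\nu g_2,\gamma g_3).
$$

For $\varepsilon=1$, the system $T=0$ is the leading part of the equations for $u_\theta,u_z,w_z$. In general, $T$ is the flux that the pulses must carry. Any $\varepsilon>0$ is reduced to $1$ by the substitution $(y,\Omega,\Theta)\mapsto(y/\varepsilon,\varepsilon^{1/2}\Omega,\varepsilon^{1/2}\Theta)$, which preserves the conditions below.

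We identify $\mathbb R^2$ with the span of $e_\theta,e_z$. Write $e=(e_1,e_2)=g/|g|$ and $\varpi=2\Omega e_1$. The shear is *unstable* if $0<\varpi<|g|$. In that case put $\lambda_0=\sqrt{\varpi(|g|-\varpi)}$ and, for $|\phi|<\pi/2$,

$$
\begin{gathered}
\xi(\phi)=\Big(\frac{\lambda_0\cos\phi}{\nu}\Big)^{1/2}(\sin\phi\,e_r+\cos\phi\,e^\perp),\qquad
\mathsf B(\xi)=\gamma|\xi|^2+\mu\,\xi\otimes\xi+\Omega\,e_z\times,\\
\mathcal P(\phi)=\nu|\xi|^2\,e_z\cdot\mathsf B(\xi)^{-1}e_z,\qquad
E(\phi,\varsigma)=\Big(e-\frac{\varpi}{\lambda_0}\sin\phi\,e^\perp,\ \frac{\varsigma g_3}{|g|-\varpi}\Big).
\end{gathered}
$$

We shall see that a pulse with wave vector $\xi(\phi)$ carries the flux $E(\phi):=E(\phi,\mathcal P(\phi))$. For $g_3>0$, let $\mathcal C$ be the set of positive multiples of the vectors $E(\phi,\varsigma)$ with $\mathcal P(\phi)<\varsigma<\nu/\gamma$.

**Lemma 2.1.** *We have $\frac{\nu}{\gamma+\mu}\le\mathcal P(\phi)<\frac\nu\gamma$. Every vector in $\mathcal C$ is a combination, with positive coefficients, of three linearly independent vectors $E(\phi_i)$ with $\phi_i\ne0$.*

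*Proof.* Let $v=|\xi|^2\mathsf B^{-1}e_z$ and $\hat\xi=\xi/|\xi|$. Testing the equation for $v$ with $v$ and with $e_z$ gives

$$
v_z=\gamma|v|^2+\mu(\hat\xi\cdot v)^2,\qquad 1=\gamma v_z+\mu\hat\xi_z(\hat\xi\cdot v).
$$

The first identity implies $v_z\le1/\gamma$. Equality would force $\hat\xi_z=0$, whereas $|\hat\xi_z|=e_1\cos\phi>0$. The two identities and the Cauchy–Schwarz inequality give $1\le(\gamma+\mu\cos^2\phi)v_z$. This proves the bounds, and shows that $\mathcal P\to\nu/\gamma$ as $|\phi|\to\pi/2$.

The point $(\sin\phi,\varsigma)$ is interior to the triangle with vertices $(\pm1,\nu/\gamma)$ and $(\sin\phi,\mathcal P(\phi))$. It remains to approximate these vertices by points $(\sin\phi_i,\mathcal P(\phi_i))$. ∎

We normalize by setting $\hat g=g/(2\Omega)$, $\hat P=(P_1,P_2)/(2\Omega)$ and $\mathcal R=g_3/P_3$. Write $\hat g=\ell e$ and $\hat T=\hat P-\varepsilon\nu\hat g$. For $P_3>0$, the condition $T\in\mathcal C$ reads

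$$
\begin{gathered}
0<e_1<\ell,\qquad \hat T\cdot e>0,\qquad (\ell-e_1)(\hat T\cdot e^\perp)^2<e_1(\hat T\cdot e)^2,\\
\frac1{\mathcal R}=\varepsilon\gamma+\varsigma\,\frac{\hat T\cdot e}{\ell-e_1}\quad\text{with }\ \mathcal P(\phi)<\varsigma<\frac\nu\gamma,
\end{gathered}\tag{2.3}
$$

where $\phi$ is determined by the direction of $\hat T$. Let $\mathcal K_\varepsilon(\hat P)$ be the set of $(\hat g,\mathcal R)$ satisfying (2.3).

A profile with $P_3>0$ is *admissible* at a point if $(\hat g,\mathcal R)\in\mathcal K_\varepsilon(\hat P)$. It is *relaxed* there if $(\hat g,\mathcal R)$ lies in the convex hull of this set. Both conditions are open in all variables, including $\varepsilon\ge0$. For continuous, piecewise smooth profiles we impose them on both one-sided limits.

**Lemma 2.2.** *The sets $\mathcal K_\varepsilon(\hat P)$ are connected, and local continuous selections from them can be glued. Moreover:*

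*(a) If $|\hat g|^2\le\hat g_1$ and $\hat P\cdot\hat g>\varepsilon\nu\hat g_1$, the relaxed values of $\mathcal R$ form a nonempty interval $(0,\mathcal R_+)$.*

*(b) If $\varepsilon=0$, $\hat P_1>0$ and $\hat g=(1+l,0)$ with $l>0$, then $\mathcal R$ is relaxed whenever*

$$
C|\hat P|^2/\hat P_1\le1/\mathcal R\le\hat P_1/(Cl),\qquad C=C(\nu,\gamma,\mu).
$$

*(c) Let $\varepsilon=0$, let $\hat P$ be a positive multiple of $(1,\alpha)$ with $\alpha\ge-\frac12$, and let $\hat g=(1,l)$ with $0<l\le\frac12$. Then some $\mathcal R$ is admissible.*

*Proof.* A point of $\mathcal K_\varepsilon$ is obtained by choosing $e$, $\ell$ and $\varsigma$ in turn, each in an open interval. The directions form the arc $e_1>0$, $\hat P\cdot e>\varepsilon\nu e_1$, and the interval for $\ell$ begins at $e_1$. This gives connectedness. Selections are glued by partitions of unity, one coordinate at a time.

As $\ell\downarrow e_1$ we have $\mathcal R\to0$. One end of the arc has $e_1=0$, so $0\in\overline{\mathcal K_\varepsilon}$. The open convex hull therefore contains $(0,1]\cdot\mathcal K_\varepsilon$, and (a) follows.

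In (b), the hypothesis implies $l\le l':=\hat P_1^2/|\hat P|^2$. Take admissible points over $(1+l,0)$ and $(1+l',0)$, multiply the second by $(1+l)/(1+l')$, and use convexity.

In (c), the first line of (2.3) reduces to $1+\alpha l>0$ and $(l-\alpha)^2<1+\alpha^2$. Both hold. ∎

Given $X_c>0$, let $\zeta(X)$ be smooth and nondecreasing. We take it equal to $0$ for $X\le X_c$, to $e^{-1/(X/X_c-1)}$ just beyond $X_c$, and to $1$ for large $X$.

**Theorem 2.3.** *Let $\varepsilon=1$. There exist $h=1/N$ with $N\ge10$ an integer, a number $X_c>0$, and a profile with $\Omega,\psi/y,\Theta,p$ smooth on $\mathcal D$, such that the following hold.*

*(i) On $X\le X_c$ it agrees with a solution of $T=0$ that is analytic on $[0,X_c']\times[-1,1]$ for some $X_c'>X_c$. Just beyond $X_c$, the two differ by $\zeta$ times a smooth function. On the axis, $W=2\eta q^{-1/2-h}$ and $\Theta>0$.*

*(ii) On $X_c\le X\le\infty$, the shear is unstable, $g_3>0$, and $T/\zeta$ is smooth and belongs to $\mathcal C$.*

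*(iii) At $z=t=0$, the functions $\Gamma$ and $W$ are nonzero multiples of $y^{-h}$ and $y^{-1/2-h}$. Also $\Theta=\partial_yM+\partial_zM'$, where $M,M'$ are smooth and homogeneous on $\mathcal D$ and $M|_{y=0}=0$.*

## 3. The proof of Theorem 2.3

We construct an outer profile, then a core, and then join them. The first lemma keeps such modifications local.

**Lemma 3.1.** *Suppose that $\Gamma$ and $W$ are nonzero multiples of $y^{-h}$ and $y^{-1/2-h}$ on an interval $I$. Then the differentials of the six moments over $I$ and of $\int_I\Omega^2$, with respect to perturbations of $(\Gamma,W,\Theta)$ in $C_c^\infty(I)^3$, are linearly independent.*

*Proof.* Variations of $\Theta$ enter $m_3,m_5$ with the independent weights $1,W$. Variations of $\Gamma$ enter $m_1,m_4,m_6,\int\Omega^2$ with the weights $1,W,-\Omega,\Omega/y$, which are distinct powers of $y$. The remaining functional is $\int W$. ∎

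Independence persists for nearby profiles. By the implicit function theorem, any small smooth $\eta$-dependent change in $(m_1,\dots,m_6,p)$ to the right of $I$ can be produced by a perturbation supported in $I$. We call this a *repair*. In a repair, $\Theta$ may equivalently be replaced by $\vartheta$.

In particular, suppose $(\Omega,W,\vartheta)$ is changed to the left of $I$ by an amount that is small in

$$
\|f\|_*=\sup|f|+\sup_\eta\int|f_\eta|\,dX .
$$

By (2.2), after a repair $P$ changes little on compact sets away from the axis, and nothing changes to the right of $I$.

**Lemma 3.2.** *For all small $h>0$ there is a continuous, piecewise smooth profile, marked by a superscript $o$, with $c>0$ and the following properties for $\varepsilon=0$.*

*(a) It is relaxed on $X\ge\frac12$. For some $X_1$, it is smooth and admissible on $X_1\le X\le\infty$, with smooth fluxes there. It satisfies Theorem 2.3(iii), except that $M$ has corners where the profile does.*

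*(b) On $X\le1$ we have $W^o=2\eta$, $D\Gamma^o/\Gamma^o<0$, $|D\Theta^o|<\kappa\Gamma^o_y$, and $\vartheta^o=-a(X-\frac12)_+$ with $a>0$. Also $0<\hat g_1<\frac12$ for $0<X\le1$.*

*(c) The axis pressure $\Pi(\eta)$ is analytic. The function $(DW^o+p^o_z)|_{X=0}$ has a simple zero at $\eta=0$ and no other zero.*

*Proof.* Until the last step we take $h=0$, so that $q=z^2-t$ and $q\partial_t=X\partial_X+\frac12\eta\partial_\eta$ on functions of $(X,\eta)$. We normalize $p=0$ at $y=\infty$. The parameters are chosen in the order $x_1,a_0,A,K,a,\delta$.

*Step 1. The vortex.* Let $y_c=qe^{4\eta^2}$, $x=y/y_c$ and $W_0=2z/q$. Then

$$
\partial_t\log y_c+\partial_zW_0=\frac1q,\qquad \partial_z\log y_c=\frac{2z(5-4\eta^2)}q .
$$

Hence

$$
\Upsilon:=\partial_ty_c+\partial_z(W_0y_c)=y_c/q+W_0\partial_zy_c>0.
$$

Put $\Gamma=AG(x)$ and $W=W_0k(x)$, where

$$
(G,k)=\begin{cases}(x-a_0x^2,\ 1),&x\le1,\\[2pt] \big(1-a_0+a_0(x-1),\ \frac{x_1/x-1}{x_1-1}\big),&1\le x\le x_1,\end{cases}
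$$

and both are constant for $x\ge x_1$.

On $x\le1$ we have $Dx=-x\Upsilon/y_c$, so $D\Gamma/\Gamma<0$ and $P_1>0$ off the axis. On $x\ge1$,

$$
r^2P_1=A\big(\tfrac12\Upsilon+O(a_0)\big),\qquad rP_2=-\tfrac14A^2\big(\partial_z\log y_c+O(a_0)\big)+O(1).
$$

For $1\le x\le x_1$, it follows that

$$
P_1g_1+P_2g_2=\frac{A^2}{4y^2}\Big(\frac{y_c}q-\frac{W_0\partial_zy_c}{x_1-1}+O(a_0+A^{-2})\Big)>0
$$

if $x_1$ is large, $a_0$ is small and $A$ is large. Moreover, $\hat g=(1-xG'/G,\,O(1/A))$, and $\hat g_2=0$ outside $[1,x_1]$. Thus Lemma 2.2(a) applies for every $X>0$. The axis pressure is $-CA^2/y_c$ with $C>0$, which gives (c) for large $A$.

We keep this profile on $X\le X_0:=e^4x_1$ and write $\Gamma_0=AG(x_1)$. The next step changes $p$ there only by a constant multiple $O(a^2+\delta)$ of $1/q$.

*Step 2. The outer velocity.* Let $s=\log(X/X_0)$ and $\sigma=\delta s$, and define $X_1$ by $\sigma=0.9$. On $[X_0,X_1]$ set

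$$
\Gamma_s=-\Gamma_0(a^2/X+\delta),
$$

and let $\Gamma=\Gamma_1\approx0.1\,\Gamma_0$ be constant afterwards. Add $rJ$ to $\psi$, where

$$
J=J_0(\sigma)-\delta\,b(\eta)\chi(\sigma).
$$

Here $J_0$ increases from $0$ to $\Gamma_1/\sqrt2$ on $[0.2,0.7]$, with $J_0'\le\Gamma_0/4$. The function $\chi\ge0$ is a nonzero bump in $(0.7,0.8)$. Thus $W=(J+2J_s)/r$ for $X\ge X_0$.

For $X\ge X_1$ we have $W^2=y\Omega^2$, and

$$
m_6=S_0(\eta)+\frac12\int_0^{0.9/\delta}(J+2J_s)^2ds+\text{const},\qquad S_0=\Gamma_0^2\eta^2+4\eta^2e^{4\eta^2}\!\int k^2dx .
$$

We choose $b=S_0/\int J_0\chi\,d\sigma+O(\delta)$ so that $m_6$ is independent of $\eta$. Note that $\eta S_0'\ge0$.

Put $Q=a^2s+\delta(X-X_0)$. For $0\le\sigma\le0.1$ we have $W=0$ and $V=O(1)$. Therefore

$$
r^2P_1=r^2P_1|_{X_0}+\Gamma_0Q+O(a^2+\delta s),\qquad rP_2=O(1).
$$

Thus $\hat P_1\approx1+Q$, $|\hat P_2|\le C\sqrt X$ and $\hat g_1-1\approx a^2/X+\delta$. By Lemma 2.2(b), the profile is relaxed in this range if

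$$
C\Big(1+Q+\frac X{1+Q}\Big)\le\frac1{\mathcal R}\le\frac{X(1+Q)}{C(a^2+\delta X)},\tag{3.1}
$$

where $C$ is independent of $a$ and $\delta$.

For $0.1\le\sigma\le0.9$, advection and pressure contribute $O(\sqrt X)$ to $r^2P_1$ and $r^2P_2$. This is negligible because $X\ge e^{0.1/\delta}$. The time derivatives give

$$
\hat P=\frac{\Gamma_0\delta X}{2\Gamma}\big((1,\alpha)+O(\delta)\big),\qquad \hat g=\Big(1,\frac{J_0}{2\Gamma}\Big)+O(\delta),\qquad \alpha=\frac{\eta b'\chi-2J_0'}{\Gamma_0}.
$$

In the limit $\delta\to0$ we have $\alpha\ge-\frac12$. For $\varepsilon=0$, condition (2.3) is unchanged when $\hat P$ and $1/\mathcal R$ are multiplied by the same positive number. Lemma 2.2(a),(c) and a partition of unity therefore give a smooth $d(\sigma,\eta)>0$, independent of $\delta$, such that

$$
1/\mathcal R=\delta X\,(d+o(1))\tag{3.2}
$$

is relaxed in this range and admissible at $\sigma=0.9$. We may take $d$ equal to a large constant $K$ for $\sigma\le0.1$, and independent of $\eta$ for $\sigma\ge0.8$.

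*Step 3. The microrotation.* Let $c=\delta^{1-a}/(1+2K)$. Define a continuous $\vartheta$ by

$$
\begin{aligned}
\vartheta&=-a(X-\tfrac12)_+&&(X\le X_0),\\
\vartheta_s&=-aX^{a-1}&&(X_0\le X\le1/\delta),\\
\vartheta&=\text{const}+c\,\big(-s+N_0(\sigma)+\delta N_1(\sigma,\eta)\big)&&(1/\delta\le X\le X_1),\\
\vartheta_s&=-c&&(X\ge X_1).
\end{aligned}
$$

Here $N_0'=-2d(\sigma,0)$, $N_1(\sigma,0)=0$ and $\frac12\eta\partial_\eta N_1=-2(d-d(\sigma,0))$. We use the identities

$$
\mathcal R=-2\vartheta_s/F,\qquad q\partial_t\Theta=c+\vartheta_s+\tfrac12\eta\vartheta_\eta .
$$

On $X\le X_0$ we have $D\Theta=O(a+c)$. This completes (b), and Lemma 2.2(a) shows that the profile is relaxed on $[\frac12,X_0]$.

On $[X_0,1/\delta]$,

$$
F=2\kappa\Gamma+X^a-X_0^a-cX+O(a+c)\approx X^a .
$$

Indeed, $cX\le X^a/3$, and $cX\to0$ as $\delta\to0$ where $X^a\le4$. Hence $1/\mathcal R\approx X/a$. For small $\delta$ we also have $(a^2+\delta X)/(1+Q)\le2a^2$, because $Q\to\infty$ where $\delta X\ge a^2$. So (3.1) holds when $a$ is small.

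On $[1/\delta,X_1]$ we have $q\partial_t\Theta=-2c\delta(d+O(\delta))$. Advection contributes $O(cs)$ to $F$ for $\sigma\le0.1$, and $O(c\sqrt X)$ afterwards. Consequently

$$
F=2c\,(K/\delta+\delta Xd)(1+o(1)),\qquad 1/\mathcal R=(K/\delta+\delta Xd)(1+o(1)).
$$

This gives (3.2). For $\sigma\le0.1$, the lower bound in (3.1) holds because $K$ is large and $1+Q\ge\delta X$. The upper bound holds because $K(1+\delta^2X)/(1+Q)\to0$. On $[X_1,2X_1]$, the normalized quantities keep their values at $X_1$ up to relative errors $o(1)$, so the profile is admissible there.

*Step 4. The far field and positive $h$.* Let $\tilde q=z^2y^{2h}-t$. Consider the model whose first three moments are

$$
m_1=y^{-h}(\Gamma_1y+k_1\tilde q),\qquad m_2=j_h\,ry^{-h},\qquad m_3=y^{-h}\big((c/h+k_2)y+k_3\tilde q\big).
$$

Its other densities are finite sums of powers of $y$. We define $m_4,m_5,m_6,p$ by termwise integration. The only vanishing denominator as $h\to0$ occurs in the leading term of $m_6$. Choose $j_h=\Gamma_1/\sqrt2+O(h)$ so that this term is $k_4y^{-2h}$.

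The model is smooth at $X=\infty$. Written in terms of $\vartheta$, it has a limit as $h\to0$, in which $\hat P,\hat g,\mathcal R$ are constant. We may also add $(\partial_z\Phi,-\partial_t\Phi)$ to $(m_1,m_4)$ with $\Phi=k_5q^{3/2-2h}$, and to $(m_3,m_5)$ with $\Phi=k_6q^{3/2-2h}$. By (2.2), this does not affect the fluxes.

For $h=0$, choose the $k_i$ so that the fields and moments of our profile agree with those of the model at $\eta=0$, $X\ge X_1$. The pressure and $m_6$ then agree for all $\eta$. The other discrepancies come from the region $\sigma\le0.8$ and from the terms $\partial_z\Phi$. After scaling $X$ by $X_1$, $W$ by $X_1^{-1/2}$ and $\vartheta-\vartheta(X_1)$ by $c$, they are $O(e^{-1/(30\delta)})$ in $C^1$. A repair on $[X_1,2X_1]$ removes them and preserves admissibility.

For small $h>0$, keep the same functions of $(X,\eta)$ on $X\le3X_1$. Interpolate to the model on $[3X_1,4X_1]$ and repair on $[4X_1,5X_1]$. The strict conditions persist by (2.1) and compactness, and the zero in (c) stays at $\eta=0$ by symmetry.

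Finally, take $M=m_3-\partial_z(\chi_\infty\Phi)$ and $M'=\partial_y(\chi_\infty\Phi)$. Here $\Phi=k_6q^{3/2-2h}$, and $\chi_\infty(X)$ is a cutoff to large $X$. ∎

Replace $\Pi$ by $\Pi+j\eta$ with $j>0$ small, and let $\mathcal A(\eta)$ be the resulting axis value of $DW+p_z$. It has a single simple zero $\eta_*\ne0$. The axis value

$$
H=\eta(\tfrac52-h-2\eta^2)/L
$$

of $\mathcal H$ vanishes only at $0$, so $H_*:=H(\eta_*)\ne0$.

Near $\eta_*$ the axial shear is too weak to destabilize the core. We spin the core down there instead. Choose, in this order, $\Lambda$ and $B$ large and $\rho$ and $\varepsilon$ small. Put

$$
Y=\frac X{\varepsilon\nu\rho},\qquad x=\frac{\eta-\eta_*}{\Lambda\rho H_*},\qquad \omega=\frac1{1+x^2},\qquad \Xi=e^{-4\Lambda\arctan x}.
$$

Unmarked constants below are independent of $\Lambda,B,\rho,\varepsilon$. Constants marked $B$ may also depend on $\Lambda$.

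**Lemma 3.3.** *The system $T=0$ has an analytic solution on $0\le Y\le2$ with axis data*

$$
\Omega=\rho^{-2/3}\Xi,\qquad W=2\eta,\qquad \vartheta=-\rho^{1/3}B\arctan x,\qquad p=\Pi+j\eta .
$$

*On $Y\le1$, it satisfies $C_\Lambda^{-1}\le\rho^{2/3}\Omega\le C_\Lambda$ and*

$$
\begin{gathered}
\rho\mathcal H\partial_\eta\log\Omega=-4\omega+O\big((\omega+\rho)/\Lambda\big),\qquad W_Y=\rho\big(\tfrac12\mathcal A+O(\rho)\big),\qquad W_\eta=2+O(\rho),\\
|\vartheta|\le C_B\rho^{1/3},\qquad \mathcal H\vartheta_\eta\le C_B\rho^{1/3}.
\end{gathered}\tag{3.3}
$$

*At $Y=1$, the shear is unstable and $g_3>0$. There we also have $\hat g_1>1$ for $|x|\le x_0$, where $x_0\in(0,\frac12)$ is absolute.*

*Proof.* Let $\Delta_n=2(Y\partial_Y^2+n\partial_Y)$ and $\beta=\rho D\Gamma/\Gamma$. The equations are

$$
\Delta_2\Omega=\beta\Omega,\qquad \Delta_1W=\rho(DW+p_z),\qquad \frac\gamma\nu\Delta_1\vartheta=\rho\big(D\Theta-4\kappa(Y\Omega)_Y\big),
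$$

with $p_Y=\varepsilon\nu\rho\,\Omega^2$. Write $\Omega=\rho^{-2/3}\Xi(1+\varphi)$ and $W=2\eta+\rho v$. Since $\rho\omega|x|\le\sqrt\rho\,(\omega+\rho)$, we have $\omega H/H_*=\omega+o(\omega+\rho)$ as $\rho\to0$. By (2.1),

$$
\Delta_2\varphi+4\omega(1+\varphi)=\frac{\mathcal H}{\Lambda H_*}\varphi_x+\mathcal N_1,\qquad \Delta_1v-\mathcal A=\frac{\mathcal H}{\Lambda H_*}v_x+\mathcal N_2 .
$$

We use the norm of Lemma A.1, centered at any real $x$. On bounded sets, $\mathcal N_1$ has size and Lipschitz constant $O(\rho)+o(\omega)$. For $\mathcal N_2$ these are $O(\rho)$, including the pressure term once $\varepsilon$ is small. Lemma A.1 gives a solution. Solutions with different centers agree, since the axis data determine their Taylor series in $Y$.

Comparing with the approximate solutions $0$, $\frac12Y\mathcal A$ and $\mathcal J(4\omega Y)-1$, we obtain

$$
\varphi=O(\omega+\rho),\qquad v=\tfrac12Y\mathcal A+O(\rho),\qquad 1+\varphi=\mathcal J(4\omega Y)+O(1/\Lambda),
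$$

where $\mathcal J(s)=\sum_{k\ge0}\frac{(-s/2)^k}{k!(k+1)!}$. The same bounds hold for derivatives in $Y$ and $x$. The alternating series shows that $\mathcal J>0$ on $[0,4]$ and $(s\mathcal J)'(4)<-0.19$. This proves the first line of (3.3), and gives $\hat g_1>1$ at $Y=1$, $|x|\le x_0$.

Since $\mathcal V=-1+O(h+\rho)$,

$$
\beta=-4\omega-\rho(1+O(h))+O((\omega+\rho)/\Lambda)<0 .
$$

Hence $\hat g_1>0$. For $|x|\ge x_0/2$ we have $|\mathcal A|\ge\Lambda\rho/C$. Therefore $|\hat g_2|=|W_Y|/(\Omega\sqrt{2\varepsilon\nu\rho})$ at $Y=1$ tends to infinity there as $\varepsilon\to0$. This proves instability.

Next write $\vartheta=\rho^{1/3}(\vartheta_1-B\arctan x)$, and let $\Sigma=4\kappa\Xi-\rho^{2/3}c\,\mathcal U|_{Y=0}\ge C_\Lambda^{-1}$. The linear equation for $\vartheta_1$ has the form

$$
\frac\gamma\nu\Delta_1\vartheta_1=-\Sigma-\frac{B\omega}\Lambda+\frac{\mathcal H}{\Lambda H_*}\partial_x\vartheta_1+O_\Lambda(\omega)+O_B(\rho).
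$$

Since $\Sigma_x=O_\Lambda(\omega+\rho)$ and $\omega_x=O(\omega)$, Lemma A.1 yields

$$
\vartheta_1=-\frac{\nu Y}{2\gamma}\Big(\Sigma+\frac{B\omega}\Lambda\Big)+O\Big(\frac{B\omega}{\Lambda^2}\Big)+O_B(\rho)
$$

for large $B$, again with derivatives. Thus $\vartheta_Y<0$, and

$$
\rho^{-1/3}\vartheta_x=-B\omega(1+O(1/\Lambda))+O_B(\rho).
$$

Where $\mathcal H/H_*<0$, the variable $\eta$ is bounded away from $\eta_*$, so $\omega\le\rho$. The second line of (3.3) follows. ∎

**Lemma 3.4.** *The core on $Y\le1$ extends to a continuous, piecewise smooth profile that is relaxed on $Y\ge1$. For $X\ge6X_1$, this profile and its moments agree with those of Lemma 3.2.*

*Proof.* Let the subscript $e$ denote values at $Y=1$, and put $Y_1=\rho^{-7/6}$. For $Y\ge1$ and $X\le1$, set

$$
\Omega=\max(\Omega_eY^{-1/2},\Omega^o),\qquad \vartheta=\vartheta^o+\vartheta_e\,(X\chi(X))',
$$

where $\chi=1$ for $X\le\frac12$ and $\chi=0$ for $X\ge\frac34$, with $0\le\chi\le1$. The two branches of $\Omega$ cross once and transversally, at $Y\approx\rho^{-4/3}\gg Y_1$.

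On $[1,Y_1]$, determine $W$ by $\hat g_2=-\chi_1(x)/4$. Here $|\chi_1|\le1$ and $\chi_1\mathcal A\ge0$, with $\chi_1=0$ for $|x|\le x_0/2$ and $|\chi_1|=1$ for $|x|\ge x_0$. The resulting change in $W$ tends to zero with $\varepsilon$. Keep $W$ constant in $X$ from there to $X=\frac34$, and interpolate linearly to $2\eta$ at $X=1$. Use the outer profile for $X\ge1$.

Put $\pi=\hat P/(\varepsilon\nu)$. For $X\le\frac12$, (3.3) and Lemma 3.2(b) give $\beta\le-\rho/C$. They also give $\beta\le-2$ when $|x|\le x_0$ and $Y\le Y_1$. The definition of $P_1$ yields

$$
Y\partial_Y\pi_1=-(1-\hat g_1)\pi_1-\tfrac12Y\beta,
$$

and $\pi_1|_{Y=1}$ is the core value of $\hat g_1$. Hence $\pi_1>0$ throughout, and $\pi_1>1$ if $|x|\le x_0$ or $Y\ge Y_1$.

For $Y\le Y_1$ we have $DW+p_z=\mathcal A+O(\rho)$. So on $|x|\ge x_0/2$, the quantity $\pi_2$ has the sign of $-\mathcal A$, and $|\pi_2|\to\infty$ as $\varepsilon\to0$. Thus $|\hat g|^2<\hat g_1$ and $\pi\cdot\hat g>\hat g_1$ for all $Y\ge1$, $X\le\frac12$.

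In the same region $F>0$. Indeed, $F>0$ at $Y=1$, and $F_y=2\kappa\Gamma_y-D\Theta>0$ by (3.3) and Lemma 3.2(b). Lemma 2.2(a) therefore applies, although $g_3=0$ so far.

For $X\ge\frac12$, the quantities $\hat P,\hat g,g_3$ differ from their outer values by $O(j)+O_B(\rho^{1/3})$. So does $F$, apart from the term

$$
-X\chi\,\mathcal H\vartheta_e'\ge-C_B\rho^{1/3}.
$$

This term is supported where Lemma 2.2(a) applies, and there an increase of $F$ is harmless. Because $\int(X\chi)'dX=0$, the errors in the pressure and moments at $X=1$ are $O(j+\rho)$ in $C^1$. We repair them on $[5X_1,6X_1]$.

Finally, we make an arbitrarily small change in $\vartheta$ on $Y\ge1$, keeping its edge value, so that $g_3>0$ also for $X\le\frac12$. One more repair completes the construction. ∎

*Proof of Theorem 2.3.* Let $X_c$ correspond to $Y=1$, and mark the core solution by a superscript $c$. On $1\le Y\le1+d_0$, prescribe

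$$
(\Omega_X,W_X)=(1-\zeta)(\Omega^c_X,W^c_X),\qquad \vartheta_X=(1-b_1(\eta)\zeta)\vartheta^c_X .
$$

For smooth $f$, the substitution $l=d/(1+d\tau)$ shows that $\int_0^de^{-1/l}f(l)\,dl$ is $d^2e^{-1/d}$ times a smooth function. The changes in the fields and in $P$ are therefore smooth multiples of $(Y-1)^2\zeta$. So $T/\zeta$ is smooth, and it equals $\varepsilon(\nu g,\gamma b_1g_3)$ at $Y=1$. Choose $b_1$ so that this vector lies in $\mathcal C$, with $\phi=0$.

For small $d_0$, the profile is admissible on this collar. The mismatch at its outer end is $O(d_0)$ in $C^1$. A fixed cutoff and a repair remove it and preserve the relaxed condition.

Next mollify across the finitely many corners. The change is small in $\|\cdot\|_*$, and the new radial derivatives are averages of the old ones. By convexity, the repaired profile is still relaxed.

The profile is now smooth, and it is admissible near the core and for $X\ge2X_1$. For frozen $\Omega$ and $P$, the pair $(\hat g,\mathcal R)$ is a linear coordinate for $f_X$, where $f=(\Omega,W,\vartheta)$. Lemmas 2.2 and A.3 give loops $\mathsf l(X,\eta,\tau)$ of admissible derivatives with mean $f_X$, constant near both ends of the remaining interval. Replace $f$ by

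$$
f+\frac1n\int_0^{nX}\big(\mathsf l(X,\eta,\tau)-f_X\big)\,d\tau .
$$

The change is $O(1/n)$ in $\|\cdot\|_*$, and the new derivative is $\mathsf l(X,\eta,nX)+O(1/n)$. For large $n$, the repaired profile is admissible for all $X>X_c$. Rescaling to $\varepsilon=1$ completes the proof. ∎

## 4. The proof of Theorem 1.1

We fix the profile of Theorem 2.3. The auxiliary letters of Section 3 are now free.

Let $\varrho\approx y+q$ be smooth on $\mathcal D$ and homogeneous of degree one. We work in $0<\varrho<\varrho_0$. A function is *negligible* if all its derivatives are $O(\varrho^n)$ for every $n$. Identities for residuals are understood modulo negligible functions. Put

$$
\varepsilon=\varrho^h,\qquad \lambda=\varepsilon^{-\sigma}.
$$

The symbol $a-$ stands for $a-C\sigma$, with $C$ absolute. Only finitely many such constants occur, and we fix $\sigma>0$ so that each $C\sigma\le\frac1{20}$.

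**Local units.** Near a given point we freeze $\varrho$ and measure length, time, $u$, $w$ and $p$ in the units

$$
\varrho^{1/2},\qquad \varrho^{1+h},\qquad \varrho^{-1/2-h},\qquad \varrho^{-h},\qquad \varrho^{-1-2h}.
$$

Then the diffusion terms and $2\kappa\nabla\times u$ acquire a factor $\varepsilon$. The terms $2\kappa\nabla\times w$ and $4\kappa w$ acquire $\varepsilon^{N+1}$. The profile is a bounded smooth function of the *slow variables* $(r,\varepsilon z,\varepsilon t)$, while $u_r$ and $T$ are $O(\varepsilon)$. On $X\ge X_c$ we have $r\approx1$. All estimates below are in these units.

**The auxiliary time.** Our fields depend on an additional variable $s$. In the end we set

$$
s=t+y^{1+h-9\sigma h}\tag{4.1}
$$

in the original units. Derivatives in the equations are total derivatives. Thus $\partial_t$ includes $\partial_s$, and $\partial_y$ includes $s_y\partial_s$, where $s_y\approx\lambda^9$.

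Functions are periodic in $s$. Locally the period is a power of two in the original units, and it is $\approx\lambda^3$ in local units. We write $\langle\cdot\rangle$ for the average in $s$, and call a function *slow* if it depends on neither $s$ nor $\theta$.

Let $\mathcal M^a$ be the class of $\theta$-independent functions with

$$
|\partial_{\rm slow}^i\partial_s^kf|\le C_{ik}\,\varepsilon^a\zeta\,\lambda^{5i-2k}\qquad(i,k\ge0).
$$

For vectors this refers to cylindrical components.

We call the $\theta$-averaged equations for $\Gamma=ru_\theta$, $u_z$ and $w_z$ the *balance equations*. In the original units their left sides are the averages of

$$
\begin{aligned}
&\partial_t\Gamma+\partial_y(ru_r\Gamma-4\nu y^2\Omega_y+4\kappa yw_z)+\partial_z(u_z\Gamma-\nu\Gamma_z-2\kappa rw_r)-4\kappa w_z,\\
&\partial_tu_z+\partial_y(ru_ru_z-2\nu y\partial_yu_z-2\kappa rw_\theta)+\partial_z(u_z^2+p-\nu\partial_zu_z),\\
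&\partial_tw_z+\partial_y(ru_rw_z-2\gamma y\partial_yw_z-2\kappa\Gamma)+\partial_z(u_zw_z-\gamma\partial_zw_z-\mu\nabla\cdot w)+4\kappa w_z .
\end{aligned}\tag{4.2}
$$

Put $\mathbf T=(r^2T_1,rT_2,rT_3)$.

**Lemma 4.1.** *There is a smooth axisymmetric background, with divergence-free velocity, that differs from the profile by $O(\varepsilon)$ with all slow derivatives. It has the same $u_z,w_z$ on the axis. Its balance residuals are*

$$
\partial_y(R-\mathbf T)+\partial_zS,\qquad R\in\mathcal M^{2-},\quad S\in\mathcal M^{1-},
$$

*and its other residuals lie in $\mathcal M^{1-}$.*

*Proof.* Starting from the analytic solution in Theorem 2.3(i), expand $\Omega,W,\Theta,p,w_r/r,w_\theta/r$ in relative powers of $q^h$. This is consistent because $1/h$ is an integer.

At each order, the term $\Omega e_z\times w$ determines $w_r/r$ and $w_\theta/r$ algebraically from earlier orders. The radial equation determines the pressure by integration. The balance equations then form a linear system covered by Lemma A.2, which we solve with zero axis data. Borel summation with cutoffs in $q$ gives fields with negligible residual on $X\le X_c'$.

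Add the terms of positive order to the profile, cutting them off inside $(X_c,X_c')$. For $\Gamma,W,\Theta$, apply the cutoff to their primitives in $y$. By (4.2) and Theorem 2.3(iii), the residuals have the stated form with $R=O(\varepsilon^2)$, $S=O(\varepsilon)$ and $R|_{y=0}=0$. The other residuals are $O(\varepsilon)$.

It remains to obtain the weight $\zeta$. Near the core, the residuals themselves, after removing $-\partial_y\mathbf T$, have this weight up to powers of $(X-X_c)^{-1}$, by Theorem 2.3(i). Let $\chi(X)$ be a compactly supported cutoff equal to $1$ near $[0,X_c]$. Write $\chi S=\partial_yS_1+S_2$, where $S_1$ vanishes on the axis and for large $X$, and $S_2$ is supported in a compact part of $X>X_c$. Move $\partial_zS_1$ into $R$. Near the core, $R$ is then the primitive of that weighted residual and has the same weight.

The negative powers of $X-X_c$ cost only logarithms where $X-X_c\ge|\log\varrho|^{-2}$. The remaining part is negligible. ∎

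**Pulses.** Cover $\{X\ge X_c(1+2/\lambda)\}$ by boundedly overlapping boxes of side $\approx\lambda^{-5}$ in the slow variables. Choose a subordinate partition $\sum\chi^2=1$. On the uncovered set $\zeta$ is negligible.

Give each box three labels $j$. Their angles $\phi_j$ come from Lemma 2.1 applied to $T/\zeta$ at the center. By compactness, finitely many triples of angles suffice, with uniform margins.

Assign to each label a period $L_j\approx\lambda^3$ as above, and a *slot* $I_j+L_j\mathbb Z$ with $|I_j|=c_0L_j$. Labels whose boxes meet receive disjoint slots. This can be done one label at a time: a label has boundedly many neighbors, and each excludes at most a fraction $Cc_0$ of the positions. Let $v$ be the time $s$ measured from the center of a slot, and put $x=v/\lambda^2$.

In the units of the box center, let

$$
\xi^j=\xi(\phi_j)+\lambda^{-4}(\operatorname{sgn}\phi_j)e+O(\varepsilon^{1/2}).
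$$

The last term is chosen so that $\varepsilon^{-1/2}r_j\xi^j_\theta$ is a nonzero integer. With $\omega=r_j\xi^j_\theta\Omega+\xi^j_zW$, define

$$
\Phi_j=\varepsilon^{-1/2}\Big(r_j\xi^j_\theta\theta+\xi^j_zz+\xi^j_rr+\int_{r_j}^r\omega s_r\,dr-v\omega\Big).
$$

The integral cancels the radial derivative of $v$. Hence the material derivative of $\Phi_j$ along the background is $O(\varepsilon^{1/2-})$, and

$$
\xi:=\varepsilon^{1/2}\nabla\Phi_j=\xi(\phi_j)+\lambda^{-2}x\,|g|(\operatorname{sgn}\phi_j)e_r+O(\lambda^{-3}(1+|x|)).\tag{4.3}
$$

Let $\mathcal W^a$ consist of real sums $\sum_j\sum_{0<|n|\le n_0}f_{jn}e^{in\Phi_j}$. The coefficients are independent of $\theta$, are supported in the box and slot of $j$, and satisfy

$$
|\partial^i_{\rm slow}\partial_s^kf_{jn}|\le C_{ikl}\,\varepsilon^a\sqrt\zeta\,\lambda^{5i-2k}(1+|x|)^{-l}\qquad(i,k,l\ge0).
$$

A *wave of order $a$* is a triple $(u',w',p')$ with $u'=\nabla\times A$, where $u',w'\in\mathcal W^a$ and $A,p'\in\mathcal W^{a+1/2}$.

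Different labels have disjoint supports. Each velocity harmonic satisfies $in\nabla\Phi_j\cdot u'_{jn}=-\nabla\cdot u'_{jn}$, so advection by a wave does not lose $\varepsilon^{-1/2}$. The transport terms therefore obey

$$
\begin{aligned}
\text{waves of orders }a,b&\ \longrightarrow\ \mathcal W^{a+b-}+\mathcal M^{a+b-},\\
\text{a wave of order }a\text{ and a field in }\mathcal M^b&\ \longrightarrow\ \mathcal W^{a+b-1/2}.
\end{aligned}\tag{4.4}
$$

Let $\mathcal L$ be the linearization of (1.1) at the background. Let $\mathcal F$ be the symmetric bilinear form associated with the $(\theta,s)$-average of $u_r'(u'_\theta,u'_z,w'_z)$.

**Lemma 4.2.** *(a) For $f\in\mathcal W^a$ there is a wave $Z$ of order $a-$ with $\mathcal LZ-f\in\mathcal W^{a+1/2-}$.*

*(b) Let $c_j$ be slow functions supported in the boxes, with $|\partial_{\rm slow}^ic_j|\le C_i\varepsilon^a\sqrt\zeta\,\lambda^{5i}$. There is a wave $Z[c]$ of order $a-$, linear in $c$, with $\mathcal LZ[c]\in\mathcal W^{a+1/2-}$. If $c'$ is another such family with exponent $a'$, then*

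$$
\mathcal F(Z[c],Z[c'])-\sum_jc_jc_j'E_j\in\mathcal M^{a+a'+1/2-}.
$$

*Here $E_j=E(\phi_j)+O(\lambda^{-1})$ is a fixed slow function with $|\partial^i_{\rm slow}E_j|\le C_i\lambda^{5i}$.*

*Proof.* Consider a harmonic $(\mathsf a,\mathsf b)e^{in\Phi_j}$ of $(u',w')$ with $\xi\cdot\mathsf a=0$. Up to relative errors $\varepsilon^{1/2-}$, the operator $\mathcal L$ acts as

$$
\begin{aligned}
&\partial_v\mathsf a+2\Omega e_z\times\mathsf a-\mathsf a_rg+\nu n^2|\xi|^2\mathsf a+\pi\xi,\\
&\partial_v\mathsf b+\mathsf B(n\xi)\mathsf b-g_3\mathsf a_re_z,
\end{aligned}\tag{4.5}
$$

where $\varepsilon^{1/2}\pi/(in)$ is the pressure amplitude. The potential with amplitude $i\varepsilon^{1/2}\xi\times\mathsf a/(n|\xi|^2)$ reproduces $\mathsf a$ with the same relative error. It thus suffices to solve (4.5). We eliminate $\pi$ by projecting onto $\xi^\perp$.

At the box center and $\xi=\xi(\phi)$, write $\mathsf a=\mathsf a_1(\cos\phi\,e_r-\sin\phi\,e^\perp)+\mathsf a_2e$. The inviscid system is

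$$
\dot{\mathsf a}_1=\varpi\cos\phi\,\mathsf a_2,\qquad \dot{\mathsf a}_2=(|g|-\varpi)\cos\phi\,\mathsf a_1 .
$$

Its eigenvectors are $(1,\pm\lambda_0/\varpi)$. With viscosity, the growth rates are $(\pm1-n^2)\lambda_0\cos\phi$. Only the rate with the sign $+$ and $|n|=1$ vanishes. As a function of $\xi_r$, that rate equals

$$
\lambda_0|\xi-\xi_re_r|/|\xi|-\nu|\xi|^2,
$$

which has a negative derivative in $|\xi_r|$ because $\phi_j\ne0$.

Extend the eigenvectors smoothly to a basis of $\xi^\perp$, with coordinates $\alpha_\pm$. For $|n|=1$, (4.3) turns the first line of (4.5) into

$$
(\partial_x+k_1x)\alpha_++k_2x\alpha_-=\lambda^2f_++\lambda^{-1}\mathcal E_+\alpha,\qquad k_3\alpha_-=f_-+\lambda^{-1}\mathcal E_-\alpha .
$$

The constants $k_1,k_3$ are uniformly positive. The $\mathcal E_\pm$ are differential operators in $x$ with polynomially bounded coefficients, and each slow derivative of these coefficients costs at most $\lambda^5$.

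The left side is triangular. It has a right inverse on Schwartz functions, since $\partial_x+k_1x$ has the right inverse

$$
f\mapsto e^{-k_1x^2/2}\int_0^xe^{k_1l^2/2}f(l)\,dl.
$$

Each Neumann step gains $\lambda^{-1}$, so finitely many steps leave a relative error $\varepsilon$. Cutting off at the ends of the slot, where $|x|\approx\lambda$, gives a negligible error. For $|n|\ge2$, and for $\mathsf b$, the leading matrix is invertible and $\partial_v=\lambda^{-2}\partial_x$ is a perturbation. This proves (a).

For (b), start the same iteration from $\alpha=(e^{-k_1x^2/2},0)$ with $f=0$. Then $\mathsf b=g_3\mathsf a_r\mathsf B^{-1}e_z+O(\lambda^{-1})$, and

$$
\mathsf a_r(\mathsf a_\theta,\mathsf a_z,\mathsf b_z)=\frac{\lambda_0\cos\phi_j}{\varpi}\,e^{-k_1x^2}E(\phi_j)+O(\lambda^{-1}),
$$

with rapidly decreasing errors. Multiply the real wave $(\mathsf a,\mathsf b)\cos\Phi_j$ by a constant $\approx\lambda^{1/2}$ to normalize the average. Then multiply by $c_j$, which commutes with (4.5), and pass to the curl of the potential. ∎

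For small $\varrho_0$, on each box we can write $T=\sum_jd_j^2E_j$ over its three labels, with $d_j\approx\sqrt{\varepsilon\zeta}$. This fixes $\varrho_0$. The *primary wave* $Z_0=Z[(\chi_jd_j)]$ has order $\frac12-$.

We consider approximate solutions consisting of the background, $Z_0$, a wave of order $0.9$, and a mean field in $\mathcal M^{0.9}$ with divergence-free velocity. Such a solution has *accuracy $a$* if:

- its nonzero harmonics have residual in $\mathcal W^a$;
- its balance residuals are $\partial_yR+\partial_zS$, with $R,S\in\mathcal M^a$ and $\langle R\rangle\in\mathcal M^{a+1/2}$;
- its other three mean residuals lie in $\mathcal M^a$.

By Lemmas 4.1 and 4.2, (4.2) and (4.4), the background plus $Z_0$ has accuracy $0.95$.

**Lemma 4.3.** *An approximate solution of accuracy $a\ge0.95$ can be improved to accuracy $a+\frac13$ by adding a mean field in $\mathcal M^{a-}$ and a wave of order $a-$.*

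*Proof. Step 1. Mean correction.* We use corrections in $\mathcal M^{a-}$ of the form

$$
(\delta\Gamma,\delta u_z,\delta w_z)=\partial_yI,\qquad r\,\delta u_r=-\partial_zI_2,
$$

with $I\in\mathcal M^{a-}$, together with $\delta p$ and $\delta w_\perp=(\delta w_r,\delta w_\theta)$. Let $rG$ be the mean radial residual. Modulo $\mathcal M^{a+0.9-}$, the changes are

$$
\begin{gathered}
\delta R=\partial_sI,\qquad \delta G=\partial_y\delta p-\Omega\,\delta\Gamma/y,\\
\delta S=(W\delta\Gamma+\Gamma\delta u_z,\ \ 2W\delta u_z+\delta p,\ \ W\delta w_z+\Theta\,\delta u_z).
\end{gathered}
$$

The residual of $w_\perp$ changes by $(\partial_s+\Omega e_z\times)\delta w_\perp$. Since $\partial_s$ gains $\lambda^{-2}$, a finite Neumann series removes that residual. We also take $I=-\partial_s^{-1}(R-\langle R\rangle)$, which leaves only $\langle R\rangle$.

If $f\in\mathcal M^b$ has zero average, then $f_1=(s_y\partial_s)^{-1}f\in\mathcal M^{b+6\sigma}$ and $f-\partial_yf_1\in\mathcal M^{b+\sigma}$. By iteration, $f$ is a $y$-derivative of an element of $\mathcal M^b$, up to any fixed order. In particular, a pressure correction removes $G-\langle G\rangle$.

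Now decompose $\langle G\rangle$ and $\langle S\rangle$ into pieces $G_n,S_n$ supported where $\varrho\approx2^{-n}$. Their integrals in $y$ are supported in $q\le C2^{-n}$. Take $C'\gg C$. By homogeneity and Theorem 2.3(iii), the seven functionals of Lemma 3.1 are uniformly independent on $C'2^{-n}\le y\le2C'2^{-n}$ for these $(z,t)$.

We can therefore choose slow $\delta\Gamma,\delta u_z,\delta w_z$ supported in that interval, with zero integrals, such that

$$
\int(G_n-\Omega\,\delta\Gamma/y)\,dy=0,\qquad \int(S_n+\delta S)\,dy=0 .
$$

Here $\delta p=\int_0^y(\Omega\,\delta\Gamma/y-G_n)$, so that $\int\delta p=\int(yG_n-\Omega\,\delta\Gamma)$. The seven conditions thus involve exactly the functionals of Lemma 3.1. All the primitives are supported where $\varrho\approx2^{-n}$. They keep the weight $\zeta$ because $\zeta$ is nondecreasing.

Up to $\mathcal M^{a+0.9-}$, we now have $G=0$ and $S=\partial_yS'$ with $S'\in\mathcal M^{a-}$. Move $\partial_zS'\in\mathcal M^{a+1-}$ into $R$. After this step $R$, $S$ and the other mean residuals lie in $\mathcal M^{a+1/2}$. By (4.4), the wave residual lies in $\mathcal W^{a-}$.

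*Step 2. Wave correction.* Cancel the wave residual by Lemma 4.2(a). By (4.4), the new wave residual lies in $\mathcal W^{a+0.4-}$. By (4.2) and (4.4), the fluxes $R,S$ and the other mean residuals now lie in $\mathcal M^{a+1/2-}$.

*Step 3. Flux correction.* On each box write

$$
\langle(R_1/r^2,R_2/r,R_3/r)\rangle=\sum_jb_jE_j,
$$

and add $Z[c]$ with $c_j=-\chi_jb_j/(2d_j)$. This is a wave of order $a-$.

By Lemma 4.2(b), the term $2\mathcal F(Z_0,Z[c])$ cancels all three components of $\langle R\rangle$ modulo $\mathcal M^{a+1-}$. The other quadratic contributions lie in $\mathcal M^{a+0.9-}$. The bounds of Step 2 persist. Since $0.4-\frac1{20}>\frac13$ and $0.9-\frac1{20}>\frac13+\frac12$, the accuracy is now $a+\frac13$. ∎

*Proof of Theorem 1.1.* Iterating Lemma 4.3 gives approximate solutions $U_n$ of accuracy $a_n=0.95+n/3$. Impose (4.1) and return to the original units. Each derivative costs at most $\varrho^{-2}$. The derivatives of order $k$ of the residual of $U_n$, and of $U_{n+1}-U_n$ and its potentials, are therefore $O(\varrho^{ha_n-2k-3})$.

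Multiply the $n$th increment by $\chi(\varrho/\varrho_n)$, where $\chi$ is a cutoff equal to $1$ near $0$. For the velocity, apply the cutoff to the vector potential, the stream function and the mean swirl. This preserves incompressibility. Choose $\varrho_n\downarrow0$ so fast that the derivatives of order $k\le n$ of the resulting increment are at most $2^{-n}\varrho^{ha_n-2k-6}$.

The sum $U$ is locally finite where $\varrho>0$. Near the origin, $U-U_n=O(\varrho^{ha_n-2k-6})$ in $C^k$ for $k\le n$. Since $n$ is arbitrary, the residual of $U$ is negligible.

Cut off $U$ in the same way to a small set $\{\varrho<\varrho'\}$ contained in $\mathcal B\times(-T_*/2,0]$. Define $(f_1,f_2)$ to be its residual. These fields are smooth up to $t=0$, including at the origin. They therefore extend to smooth compactly supported fields across $t=0$. Translating time by $T_*$ gives a solution of (1.1) starting from rest.

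By construction, $|u|\le C\varrho^{-1/2-h}$ and $|w|\le C\varrho^{-h}$, while $\varrho\ge(T_*-t)/C$. All corrections leave $u_z$ and $w_z$ unchanged on the axis near the singular point. Theorem 2.3(i), evaluated at $\eta=\frac12$, gives the matching lower bounds.

The energy estimate for (1.1) gives $(u,w)\in L^\infty L^2\cap L^2H^1$. Finally, the $L^2$ estimate for differences shows that any solution in $L^\infty(0,T_*;H^s)$, $s>\frac52$, agrees with ours before $T_*$. This contradicts the lower bounds and completes the proof. ∎

## Appendix A. Auxiliary lemmas

Recall that $\Delta_n=2(Y\partial_Y^2+n\partial_Y)$ for $n=1,2$. The regular solution of $\Delta_n\varphi=f$ with $\varphi|_{Y=0}=0$ satisfies

$$
\varphi_Y=\tfrac12\int_0^1\tau^{n-1}f(\tau Y)\,d\tau.\tag{A.1}
$$

A *radial average* means $\int_0^1\varphi(\tau Y)\,d\tau$. The first two lemmas are versions of the Cauchy–Kovalevskaya theorem, the first in a Nagumo norm.

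**Lemma A.1.** *Let $d=1-|Y|/4-2|x-x'|$. For holomorphic $f$ on $\{d>0\}$, put $\|f\|=\sup d^{1/2}|f|$. Consider a system*

$$
\Delta_n\varphi+m\varphi=f+\mathcal N(\varphi),\qquad \varphi|_{Y=0}=0,
$$

*where $m$ is bounded and holomorphic and $\|f\|<\infty$. Suppose that $\mathcal N$ is built from $\varphi,Y\varphi_Y,\varphi_x$ by products and radial averages, is affine in $\varphi_x$, and has sufficiently small holomorphic coefficients. Then the system has a solution. In the norm $\|\Delta_n\cdot\|$, its distance from a bounded approximate solution with zero axis data is at most a constant times the norm of the error.*

*Proof.* Cauchy's inequality gives $|f_x|\le Cd^{-3/2}\|f\|$. Integrating in (A.1), we obtain

$$
\sup(|\varphi|+|Y\varphi_Y|)+\|\varphi_x\|\le C\|\Delta_n\varphi\| .
$$

Radial averaging preserves these bounds. The $k$th power of $m\Delta_n^{-1}$ has norm at most $C^k/k!$, so $1+m\Delta_n^{-1}$ is invertible. The map $\mathcal N$ has a small Lipschitz constant on bounded sets. The contraction principle gives both claims. ∎

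**Lemma A.2.** *Consider a system $\Delta_n\varphi=f+\mathcal N(\varphi)$, where $\mathcal N$ is linear in $\varphi,Y\varphi_Y,\varphi_\eta$ and may contain radial averages. If $f$ and the coefficients are analytic on $[0,Y_0]\times[-1,1]$, there is an analytic solution on this set with zero axis data.*

*Proof.* Work in a convex complex neighborhood in $Y$ and a $\delta$-neighborhood in $\eta$. If $|f|\le|Y|^k/(k!)^2$, then (A.1) gives

$$
|\varphi|\le\frac{|Y|^{k+1}}{((k+1)!)^2},\qquad |Y\varphi_Y|\le\frac{(k+1)|Y|^{k+1}}{((k+1)!)^2}.
$$

In the $k$th term of the Neumann series, shrink the neighborhood in $\eta$ by $\delta/(2k)$ at each step. That term is then bounded by $(Ck|Y|/\delta)^k/(k!)^2$, which is summable. ∎

The last lemma is Gromov's loop lemma. See [9, §2.4.1], and [16] for the relative form.

**Lemma A.3.** *Let $\mathcal Q$ be a compact rectangle, and let $\mathcal K\subset\mathcal Q\times\mathbb R^3$ be open with connected fibers. Let $b$ be a smooth section of the fiberwise convex hull. Suppose that $\mathcal K$ has a continuous section equal to $b$ near a closed set $\mathcal Q_0$. Then there is a smooth family of $1$-periodic loops in the fibers of $\mathcal K$ whose means are $b$ and which are constant near $\mathcal Q_0$.*
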